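# Integral Ozsváth–Szabó invariants for closed four-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the integer-valued Ozsváth–Szabó invariant of every closed 4-manifold with $b^+>1$ is its Seiberg–Witten invariant, up to the sign left undetermined by the definition. Both are recovered from the Floer homology module of a single 3-manifold.

## 1. Notations and facts

Ozsváth and Szabó [OS5] used the cobordism maps of Heegaard Floer homology to define an invariant of closed 4-manifolds, and conjectured that it is the Seiberg–Witten invariant. This paper proves their conjecture. The Floer groups of the two theories are isomorphic, but the published isomorphisms have not been shown to commute with cobordism maps. We avoid that question by reading the closed invariants off the module structure of the groups.

Manifolds are smooth, compact and oriented. Homology has integer coefficients, except that $\widehat{HF}$ and knot Floer homology have coefficients in $\mathbb F=\mathbb Z/2$. We put
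$$\mathbb A(M)=\mathbb Z[U]\otimes\Lambda^*(H_1(M)/\mathrm{Tors}),$$
with $U$ of degree 2 and $H_1$ of degree 1. For a spin$^c$ 4-manifold let $d(\mathfrak s)=(c_1(\mathfrak s)^2-2\chi-3\sigma)/4$. When $X$ is closed and connected with $b^+>1$, the Ozsváth–Szabó invariant $\Phi_{X,\mathfrak s}$ and the Seiberg–Witten invariant $SW_{X,\mathfrak s}$ are homomorphisms $\mathbb A(X)\to\mathbb Z$ supported in degree $d(\mathfrak s)$. The first is defined only up to sign.

We treat the two theories together, writing $(T,I)$ for either $(HF^-,\Phi)$ or $(\widehat{HM},SW)$. The group $T(Y,\mathfrak t)$ is used only for connected $Y$ and torsion $\mathfrak t$, and spin$^c$ structures are often omitted from the notation. It is a $\mathbb Q$-graded module over $\mathbb A(Y)$, which acts by lowering degrees. It is bounded above and finitely generated in each degree. Its $U$-torsion submodule is denoted $T_{\rm red}$.

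We normalise the gradings so that $1\in T(S^3)=\mathbb Z[U]$ has degree 0 and the map $F_{W,\mathfrak s}$ of a cobordism has degree $d(\mathfrak s)$. A connected 4-manifold $P$ with connected boundary has a relative invariant
$$\psi(P)=F_{P\setminus B^4,\mathfrak s}(1)\in T(\partial P),\qquad\text{of degree }\ \delta(P)=d(\mathfrak s)+\tfrac12 .$$

**Theorem 1** (known results). *The following hold in both theories.*

**(F1)** *The maps $F_{W,\mathfrak s}$ are defined up to sign and are $\mathbb Z[U]$-linear. Up to sign, they intertwine homogeneous elements of the algebras of the two ends which agree in $\mathbb A(W)$. A product cobordism induces $\pm\mathrm{id}$. If a spin$^c$ structure on $W_1\cup W_2$ is determined by its two restrictions, then $F_{W_1\cup W_2}=\pm F_{W_2}F_{W_1}$.*

**(F2)** *If $b^+(P)>0$ then $\psi(P)\in T_{\rm red}$. There is a pairing $T_{\rm red}(Y)_e\otimes T_{\rm red}(-Y)_{1-e}\to\mathbb Z$, non-degenerate over $\mathbb Q$. Suppose that $X=P\cup_YQ$, that $b^+(P),b^+(Q)>0$, and that $H^2(X)\to H^2(P)\oplus H^2(Q)$ is injective. Then for $z\in\mathbb A(Y)$ of degree $d(\mathfrak s)$,*
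$$I_{X,\mathfrak s}(z)=\pm\langle z\,\psi(P),\psi(Q)\rangle .$$

**(F3)** *Up to sign, $I_{X,\mathfrak s}$ is unchanged by a blow-up, if $\mathfrak s$ is extended with $c_1=\pm1$ on the exceptional sphere.*

**(F4)** *If $P$ is a Stein domain with its canonical spin$^c$ structure and $b^+(P)>0$, then $\langle y,\psi(P)\rangle=1$ for some $y\in T_{\rm red}(-\partial P)$.*

**(F5)** *$T(Y,\mathfrak t)\cong HF^-(Y,\mathfrak t)$ as $\mathbb Q$-graded $\mathbb A(Y)$-modules.*

Statements (F1)–(F3) are in [OS5] and [KM].

For $HF^-$, (F4) is dual to Plamenevskaya's theorem [Pl] that a Stein filling sends the contact class to a generator. For monopoles, embed $P$ in a Kähler surface with $b^+>1$ whose Kähler form $\omega$ is exact on $P$ [LM]. The complement has $b^+>0$, and we take its relative invariant. By [KM] the pairing is the sum of $SW$ over the spin$^c$ structures that agree with the canonical one on both pieces. They all have the same value of $c_1\cdot[\omega]$, so the sum is $\pm1$ by [Ta1].

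With relative gradings, (F5) is [KLT, Theorem 1.4]. The grading shift is zero because the isomorphisms modulo 2 of [CGH] and [Ta2] preserve absolute gradings [HR, Ra, CG].

Finally, the *divisibility* $\operatorname{div}(x)$ of $x\in T_{\rm red}$ is the non-negative generator of the ideal $\{f(x):f\in\operatorname{Hom}(T_{\rm red},\mathbb Z)\}$. It is preserved by split injections, and by adding an element of finite order to $x$.

## 2. Statement of results

Our main result is the conjecture stated in the introduction of [OS5].

**Theorem 2.** *Let $X$ be a closed connected 4-manifold with $b^+>1$, and let $\mathfrak s$ be any spin$^c$ structure on $X$. Then*
$$\Phi_{X,\mathfrak s}=\pm SW_{X,\mathfrak s}:\mathbb A(X)\to\mathbb Z .$$

There is no hypothesis on $H_1(X)$ or on $d(\mathfrak s)$. Integer coefficients matter here. For instance, knot surgery on the K3 surface with Alexander polynomial $2t-3+2t^{-1}$ changes the invariants and the set of basic classes, but changes nothing modulo 2 [FS].

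The proof also gives a three-dimensional formula for the Seiberg–Witten invariant.

**Theorem 3.** *For $(X,\mathfrak s)$ as above there are a closed 3-manifold $Z$, a torsion spin$^c$ structure $\mathfrak t$ on $Z$ and a linear map $\zeta:\mathbb A(X)_{d(\mathfrak s)}\to\mathbb A(Z)$ with the following property. The highest infinite graded piece of $HF^-_{\rm red}(Z,\mathfrak t)$ has rank one, and if $\theta$ generates it modulo torsion, then*
$$|SW_{X,\mathfrak s}(z)|=\operatorname{div}\big(\zeta(z)\,\theta\big).$$

Earlier evidence for Theorem 2 came from computing both sides separately. This was done for the K3 surface and the canonical class of a symplectic manifold [OS4], for fibre sums [JM2], and for knot surgery [Ma]. The closest general results are the three-dimensional isomorphisms of [KLT] and [CGH, Ta2]. For the question of their compatibility with arbitrary cobordism maps see [Ii]; we do not address it.

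The method comes from Muñoz [Mu]. He determines a relative Donaldson invariant on $S^1\times\Sigma$ by closing the manifold with $D^2\times\Sigma$ and moving classes of $\Sigma$ across the cut. The constants that remain unknown are universal, and he fixes them on examples. We make both halves of an arbitrary $X$ behave like $D^2\times\Sigma$, by replacing the cores of 2-handles with surfaces of large genus. The relative invariant of such a piece spans the top degree of the Floer group, and complex surfaces show that its coefficient is $\pm1$. Acting with curves on the surfaces then restores the original 2-handles.

We need three kinds of pieces:

* disc bundles over surfaces, which carry the intersection form;
* handles of large genus along links with zero linking matrix;
* neighbourhoods of certain 2-complexes, which carry the torsion of $H_1(X)$.

They are treated in Sections 4, 5 and 6. Handles of higher genus appear in [HP], and our degree estimates follow the computations with the Borromean knot in [OS3, OS6, JM1].

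## 3. Handles of genus $g$

Let $S_g$ be a surface of genus $g$ with one boundary circle, and let $a_i,b_i$ be a standard system of curves on it. For a framed knot $K\subset\partial N$, we obtain $N(K;g)$ by attaching $S_g\times D^2$ to $N$ along $\partial S_g\times D^2$. For a framed link $L$ we write $N(L;g)$, where $g$ lists one genus for each component. Thus $N(L;0)$ is an ordinary attachment of 2-handles.

Equivalently, $N(K;g)$ is built from $N$ with $2g$ one-handles and one 2-handle along $K\#B_g$. Here $B_g\subset\#^{2g}S^1\times S^2$ is the Borromean knot [GS, OS3]. Cancelling the one-handles by further 2-handles gives an inclusion
$$N(K;g)\subset N(K;0).\tag{1}$$
It induces a bijection on spin$^c$ structures.

A framed link is *null* if its components are null-homologous and its linking matrix is zero. If $L$ is null and $\mathfrak s|_{\partial N}$ is torsion, we always extend $\mathfrak s$ over the handles in the unique way for which $c_1$ vanishes on the capped Seifert surfaces. The restriction to the new boundary is again torsion.

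The following is a relative form of a surgery formula in [OS7].

**Lemma 4.** *Let $c$ be a loop in the interior of $P$, homologous to a loop in $\partial P$, on which some class in $H^1(P)$ takes the value 1. Form $P'$ by replacing a neighbourhood $S^1\times B^3$ of $c$ with $D^2\times S^2$. Keep the spin$^c$ structure outside, and take $c_1=0$ on $D^2\times S^2$. Then $\psi(P')=\pm c\,\psi(P)$. The same holds with coefficients in $\mathbb F$.*

*Proof.* Let $W$ be the complement of the neighbourhood. Since $H^1(W)\to H^1(S^1\times S^2)$ is onto, spin$^c$ structures on $P$ and $P'$ are determined by their restrictions to the two pieces. By (F1) it is enough to show that $\psi(D^2\times S^2)=\pm c\,\psi(S^1\times B^3)$.

The invariants $\psi(S^1\times B^3)$ and $\psi(D^2\times S^2)$ lie in degrees $\frac12$ and $-\frac12$ of $T(S^1\times S^2)$. By (F5) and [OS2], both groups are $\mathbb Z$, and $c$ maps the first onto the second. Both manifolds embed in $B^4$, so a cobordism map sends each invariant to $\pm1$. Hence both are generators. ∎

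**Proposition 5.** *Let $L\subset\partial N$ be a null link with exterior $M$. Put $Y=\partial N(L;0)$ and $Z=\partial N(L;g)$. Let $a\in\mathbb A(Z)$ be the product of the curves $a_i$ of all the handles. There is a split injection of $\mathbb Z[U]$-modules $J:T(Y)\to T(Z)$ such that, for homogeneous $z\in\mathbb A(M)$,*
$$J\big(z\,\psi(N(L;0))\big)=\pm\, z\,a\,\psi(N(L;g)).$$

*Proof.* We write the argument for one component. In general the same construction is made in every handle.

Let $H\subset D^2\times[0,1]$ consist of $D^2\times[0,\frac12]$ and $g$ one-handles on its upper face. Identify the upper boundary of $H$ with $S_g$ so that the belt circles are $a_1,\dots,a_g$. Since $Y=M\cup(D^2\times S^1)$ and $Z=M\cup(S_g\times S^1)$, the subset
$$E=(M\times[0,\tfrac12])\cup(H\times S^1)\subset Y\times[0,1]$$
is a cobordism from $Y$ to $Z$. Give it the spin$^c$ structure of the cylinder and set $J=F_E$. By (F1), the complement of $E$ provides a left inverse.

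The 5-manifold $H\times D^2$ is obtained from a collar of $S_g\times D^2$ by attaching 2-handles along the loops $a_i\times0$. The opposite part of its boundary is $(D^2\times D^2)\cup(H\times S^1)$. Hence $N(L;0)\cup E$ is the result of surgery on $N(L;g)$ along these loops.

The two descriptions give the same spin$^c$ structure. Indeed, the homology of this manifold relative to $N$ is free. In degree 2 it is generated by the capped Seifert surface and the tori $b_i\times S^1$. So an extension of $\mathfrak s|_N$ is determined by the values of $c_1$ on these closed surfaces, and in both descriptions the values are zero.

Applying Lemma 4 to the $a_i$ in turn gives $\psi(N(L;0)\cup E)=\pm a\,\psi(N(L;g))$. Since $E$ retracts onto $Y$, the map $H^1(E)\to H^1(Y)$ is onto. So (F1) identifies the left side with $\pm J\psi(N(L;0))$. Finally, $J$ commutes with $z$ up to sign. ∎

**Definition 6.** Let $\mathfrak s$ be torsion on $\partial P$. We call $(P,\mathfrak s)$ *peaked* if

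1. $\mathfrak s$ is the canonical spin$^c$ structure of a Stein structure on $P$;
2. $\widehat{HF}_e(\partial P,\mathfrak s)$ vanishes for $e>\delta(P)$ and has dimension at most one for $e=\delta(P)$.

For example, $S^1\times B^3$ is peaked. A boundary connected sum of peaked manifolds is peaked, by the Künneth formula [OS2] and the additivity of $\delta$.

**Lemma 7.** *Let $P$ be peaked, with $b^+(P)>0$, and put $\delta=\delta(P)$. In both theories:*

1. *$T(\partial P)_e$ is finite for $e>\delta$, and $T_{\rm red}(\partial P)_\delta/\mathrm{Tors}$ is infinite cyclic, generated by $\psi(P)$;*
2. *$|\langle x,\psi(P)\rangle|=\operatorname{div}(x)$ for all $x\in T_{\rm red}(-\partial P)_{1-\delta}$.*

*Proof.* By universal coefficients, the bounds in Definition 6 also hold over $\mathbb Q$. Over a field, $HF^-/U$ embeds in the hat group, preserving degrees. As $HF^-$ is bounded above, $HF^-\otimes\mathbb Q$ vanishes above degree $\delta$ and has dimension at most one in degree $\delta$. By (F5) the same is true of $T$.

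By (F2), the groups $T_{\rm red}(\partial P)_\delta$ and $T_{\rm red}(-\partial P)_{1-\delta}$ both have rank at most one. By (F4), they contain elements $\psi(P)$ and $y$ whose pairing is 1. So both have rank one, and these elements generate them modulo torsion. ∎

Note that an estimate modulo 2 has given a conclusion over $\mathbb Z$. The Stein condition is easy to arrange.

**Lemma 8.** *Let $N$ be a Stein domain and $K\subset\partial N$ a framed knot. Any given extension of the canonical spin$^c$ structure over the handle comes from a Stein structure on $N(K;g)$, for all large $g$. If $N=B^4$, $K$ is the unknot with framing $n$, and $c_1$ takes the value $k$ on the zero section, it suffices that $|k|\le 2g-2-n$.*

*Proof.* We use Legendrian handle attachment [Go]. The knot $B_g$ has a Legendrian representative with Thurston–Bennequin number $2g-1$ and rotation number 0 [GS, §11.2]. Make $K$ Legendrian, and let $f$ be its contact framing minus its given framing. Connected sum with $B_g$ raises the contact framing by $2g$.

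After $\ell=f+2g-1$ stabilisations, $K\#B_g$ is the attaching circle of a Stein handle with the required framing. The choices of stabilisation give the rotation numbers $r(K)-\ell,\ r(K)-\ell+2,\dots,r(K)+\ell$. The rotation number is the relative Chern number on the handle, which determines the extension. Thus every extension occurs when $g$ is large. For the unknot take $r(K)=0$ and $f=-1-n$. ∎

## 4. The first case

We recall the knot Floer complex of $B_g$ [OS3, §9]. It has zero differential, with $\binom{2g}{g+j}$ generators whose Maslov and Alexander gradings both equal $j$, for $|j|\le g$.

For any null-homologous knot let $\widehat A_i$ be the large surgery complex of [OS3, OS6]. A generator with Maslov grading $\mathsf m$ and Alexander grading $\mathsf a$ contributes one generator to $\widehat A_i$, of degree
$$\mathsf m-2\max(0,\mathsf a-i)\ \le\ \mathsf m-\mathsf a+i .\tag{2}$$

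**Proposition 9.** *Let $D$ be the disc bundle of Euler number $n$ over a closed surface $\Sigma$ of genus $g$, and let $k=\langle c_1(\mathfrak s),\Sigma\rangle$. Then $(D,\mathfrak s)$ is peaked in each of the following cases:*

1. *$n<0$, $|k|<|n|$ and $g\ge1$;*
2. *$n>0$ and $|k|<2g-2-n<2n-|k|$.*

*Proof.* Lemma 8 gives the Stein structure. The boundary of $D$ is $n$-surgery on $B_g$. By [OS6, §§4–5], $\widehat{HF}(\partial D,\mathfrak s)$ is the homology of the mapping cone of
$$\bigoplus_i\widehat A_i\to\bigoplus_i\widehat B_i,\qquad v:\widehat A_i\to\widehat B_i,\quad h:\widehat A_i\to\widehat B_{i+n}.$$
Here $i$ runs through the residue class of $i_0=(k+n)/2$ modulo $n$. Each $\widehat B_i$ is a shifted copy of $\widehat{HF}(\#^{2g}S^1\times S^2)$. Its unique top generator has the degree $\beta_i$ of the relative invariant of $D$ with $\langle c_1,\Sigma\rangle=2i-n$. Therefore
$$\beta_i=\frac{(2i-n)^2}{4n}+\text{const},\qquad \beta_{i+n}=\beta_i+2i,\qquad\beta_{i_0}=\delta(D).$$

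Before shifting, the top of $\widehat B_i$ has degree $g$, and $\widehat A_i$ lies in degrees at most $i$ by (2). So in the cone $\widehat A_i$ lies in degrees at most
$$\beta_i+1-g+i=\tfrac12(\beta_i+\beta_{i+n})+1-g.\tag{3}$$

In case 1, $\beta_i$ has its only maximum at $i_0$. By (3), every generator of the cone except the top of $\widehat B_{i_0}$ has degree less than $\beta_{i_0}$.

In case 2, the upper inequality gives $i_0+n\ge g$ and $i_0-2n\le-g$. The map $v$ is an isomorphism for $i\ge g$, and $h$ is an isomorphism for $i\le-g$. Removing the corresponding acyclic subcomplexes leaves
$$\widehat A_{i_0-n}\oplus\widehat A_{i_0}\to\widehat B_{i_0}.$$
By (3), the source lies in degrees at most $\beta_{i_0}+1-g+(n+|k|)/2$. The lower inequality says that this is less than $\beta_{i_0}$. ∎

## 5. The second case

**Proposition 10.** *If $N$ is peaked and $L\subset\partial N$ is a null link, then $N(L;g)$ is peaked for suitable genera $g$.*

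*Proof.* Each component of $L$ bounds a Seifert surface missing the others. So after one handle is attached, the remaining components still form a null link. By induction we may assume that $L$ is a knot $K$. For large $g$, Lemma 8 gives the Stein structure.

Put $Y'=\partial N\,\#\,(\#^{2g}S^1\times S^2)$. Then $Z=\partial N(K;g)$ is zero surgery on $K\#B_g\subset Y'$. In the torsion spin$^c$ structures under consideration, the zero surgery formula gives an exact sequence
$$\widehat{HF}_{e+\frac12}(Y')\to\widehat{HF}_e(Z)\to H_{e-\frac12}\big(\widehat A_0(K\#B_g)\big).\tag{4}$$
See [OS6, §4.8] for this formula, [Ni, §3] for an arbitrary ambient manifold, and [OS1, §7], [JM1, §2] for the degrees.

By the Künneth formula [OS3], the complex of $K\#B_g$ is the tensor product of those of $K$ and $B_g$. All generators for $B_g$ have $\mathsf m-\mathsf a=0$. By (2), the last group in (4) therefore vanishes for $e>C$, where $C$ depends on $K$ but not on $g$.

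The group $\widehat{HF}(Y')$ vanishes above degree $\delta(N)+g$ and has dimension at most one there. Also $\delta(N(K;g))=\delta(N)+g-\frac12$. Once this number exceeds $C$, (4) gives the required bounds. ∎

## 6. The third case

This section is needed only when $H_1(X)$ has torsion. For $q\ge2$ let $K_q$ be the curve on the boundary of $S^1\times D^2$ that winds $q$ times along the core and once around the meridian. Attach $S_g\times[0,1]$ to the solid torus along an annular neighbourhood of $K_q$. Call the resulting 3-manifold $G(q,g)$, and put
$$R(q,g)=G(q,g)\times[-1,1]=(S^1\times B^3)(K_q;g).$$
Here $K_q$ is framed by the torus on which it lies. We have $H_1(R(q,g))=\mathbb Z/q\oplus\mathbb Z^{2g}$, with torsion generated by the core circle. Also $H_2(R(q,g))=0$ and $H^2(R(q,g))=\mathbb Z/q$.

Let $M_q$ be the exterior of $K_q$ in $S^1\times S^2$, with meridian $\mu$. Let $\mathfrak s_0$ be the restriction to $M_q$ of the torsion spin$^c$ structure on $S^1\times S^2$.

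**Lemma 11.** *The sum of $\dim\widehat{HF}(\partial R(q,g),\mathfrak t)$ over all $\mathfrak t$ with $\mathfrak t|_{M_q}=\mathfrak s_0$ is $q\,2^{2g}$.*

*Proof.* We first show that $\widehat{HFK}(S^1\times S^2,K_q)$ vanishes over $\mathfrak s_0$. In a doubly pointed diagram, grade a generator $\mathbf x$ by
$$j=\tfrac12\langle c_1(\mathfrak s_w(\mathbf x)),S^2\rangle.$$
It lies over $\mathfrak s_0$ exactly when $q$ divides $j$.

The manifold $M_q$ fibres over the circle, with fibre a sphere with $q$ holes. So it is irreducible, and for meridional sutures the fibre has sutured Thurston norm at most $q-2$. For irreducible manifolds with torus boundary, this norm is the breadth of the support of sutured Floer homology [FJR]. The values of $j$ in the support therefore lie in an interval of length $q-2$.

The spin$^c$ structures of the two basepoints differ by $PD[K_q]$. Conjugation symmetry thus makes the support symmetric about $q/2$, for one orientation of $S^2$. Hence $1\le j\le q-1$ on the support, and the vanishing follows.

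Now we use the immersed curves of [HRW1, HRW2]. A manifold with torus boundary has, for each spin$^c$ structure, a collection of curves with local systems in the punctured torus. We need three properties.

* The homology class of each curve is a multiple of the rational longitude.
* The minimal intersection number with an arc of slope $\mu$ from the puncture to itself is the dimension of the knot Floer homology. Intersections are weighted by the ranks of the local systems.
* When two such manifolds are glued and no two curves are parallel, the weighted minimal intersection number is the dimension of $\widehat{HF}$ over the given spin$^c$ structures.

The curves of $(M_q,\mathfrak s_0)$ miss the arc of slope $\mu$, so they are parallel to $\mu$. Let $r$ be their total weight. The filling $\partial R(q,0)=L(q,1)\#-L(q,1)$ has slope at distance one from $\mu$. It is an L-space with $q$ spin$^c$ structures over $\mathfrak s_0$, so $r=q$.

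The manifold $\partial R(q,g)$ is the union of $M_q$ and the exterior of $B_g$, with meridians identified. The rational longitude of the latter is not $\mu$, so none of its curves is parallel to $\mu$. Their intersection number with $\mu$ is $\dim\widehat{HF}(\#^{2g}S^1\times S^2)=2^{2g}$. The sum in the statement is therefore $r\,2^{2g}$. ∎

**Proposition 12.** *For large $g$, $R(q,g)$ is peaked with each of its spin$^c$ structures.*

*Proof.* Write $R=R(q,g)$. Lemma 8 gives the Stein structures. We bound the Floer groups from below by doubling, as is done for ribbon cobordisms in [DLVW]. Coefficients are in $\mathbb F$.

Fix $\mathfrak s$ on $R$. The double of $R$ has $b_1=2g$ and $\chi=2-4g$. Surgery on the loops $a_i,b_i$ in one half gives a rational homology sphere $\Omega$. The twice punctured $\Omega$ induces an isomorphism on $HF^\infty(S^3)$ [OS1, §9]. This map has degree zero, so it sends $1\in HF^-(S^3)$ to $1$.

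Since $H^1(R)\to H^1(\partial R)$ is onto, the composition law has a single term. By Lemma 4, the other half of the double therefore maps $w\,\psi(R)$ to $1$, where $w=a_1b_1\cdots a_gb_g$. In particular, $w\,\psi(R)$ is not divisible by $U$. Every non-zero ideal of $\Lambda^*H_1(S_g;\mathbb F)$ contains $w$, so the map
$$\Lambda^*H_1(S_g;\mathbb F)\to HF^-(\partial R,\mathfrak s;\mathbb F)/U\subset\widehat{HF}(\partial R,\mathfrak s),\qquad\lambda\mapsto\lambda\,\psi(R),$$
is injective.

The $q$ spin$^c$ structures on $R$ have distinct boundary values, because $H^2(R,\partial R)=0$. All of them restrict to $\mathfrak s_0$ on $M_q$. By Lemma 11, each of these $q$ injections is onto $\widehat{HF}(\partial R,\mathfrak s)$. Thus $\psi(R)$ spans degree $\delta(R)$, and nothing lies above it. ∎

## 7. Proof of the main theorem

**Proposition 13.** *Let $(X,\mathfrak s)$ be as in Theorem 2. After blow-ups as in (F3), there is a splitting $X=P\cup_YQ$ such that:*

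1. *$P=N(L;0)$, where $N$ is peaked and $L$ is null;*
2. *$Q$ is peaked;*
3. *$b^+(N)>0$ and $b^+(Q)>0$;*
4. *$H^2(X)\to H^2(P)\oplus H^2(Q)$ is injective, and $H_1(N)\to H_1(X)$ is onto.*

*All spin$^c$ structures here are restrictions of $\mathfrak s$.*

*Proof.* We keep the name $X$ for its blow-ups.

**Step 1: the torsion.** Write $\operatorname{Tors}H_1(X)=\bigoplus\mathbb Z/q_\alpha$, with generators $\gamma_\alpha$. We embed disjoint peaked copies of $R(q_\alpha,g_\alpha)$ whose core circles represent the $\gamma_\alpha$.

Let $R$ be the union of the copies found so far. Since $\operatorname{Tors}H_1(R)\to H_1(X)$ is injective, $\operatorname{Tors}H^2(X)\to H^2(R)$ is onto. The exact sequence
$$H_2(X\setminus R)\to H_2(X)\to H^2(R)\to H_1(X\setminus R)\to H_1(X)\to0$$
then shows that $H_1(X\setminus R)=H_1(X)$, and that $H_2(X\setminus R)$ maps onto $H_2(X)/\mathrm{Tors}$.

Represent the next generator, of order $q$, by a loop in $X\setminus R$. The curve $K_q$ on the boundary of its neighbourhood bounds a connected embedded surface outside that neighbourhood and outside $R$. Add to the class of this surface a large multiple of a class of positive square. This makes its Euler number relative to the framing of $K_q$ non-negative. Blow up points of the surface until the Euler number is zero, and add trivial handles until Proposition 12 applies. A neighbourhood of the loop and the surface is the next copy.

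When all copies are embedded, $\operatorname{Tors}H^2(X)\to H^2(R)$ is an isomorphism. Let $\Lambda\subset H_2(X)$ consist of the classes whose Poincaré duals vanish on $R$. It is the image of $H_2(X\setminus R)$. It is also a complement to the torsion, and hence a unimodular lattice.

Since $R$ is a product with an interval, it contains two disjoint parallel copies $R_1,R_2$ of itself, each a deformation retract.

**Step 2: the intersection form.** Blow up away from $R$ until $\Lambda$ is odd and $b^--b^+$ is even and non-negative. Then $\Lambda$ is diagonal. Arrange an orthogonal basis in pairs $u_j,v_j$, where $v_j^2=-1$ and $\varepsilon_j=u_j^2$ equals $1$ exactly for $j\le b^+$. For a large integer $m$ put
$$x_j=m u_j+v_j,\qquad y_j=u_j+\varepsilon_j m v_j .$$
These classes are primitive and mutually orthogonal. Their squares are $\pm m^2+O(1)$, and only the $x_j$ with $j\le b^+$ have positive square. The values of $c_1(\mathfrak s)$ on them are $O(m)$.

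For $j\le b^+$, fix disjoint connected surfaces in $X\setminus R$ representing all the $u_j$ and $v_j$. Take $m$ push-offs of the surface for $u_j$, meeting pairwise in one positive point. Resolve the intersections and tube the result to the surface for $v_j$. This represents $x_j$ by a surface with $2g-2=m^2+O(m)$.

Put $n=x_j^2$ and $k=\langle c_1(\mathfrak s),x_j\rangle$. Add trivial handles, if necessary, until $2g-2-n>|k|$. The number $2g-2-n$ is still $O(m)$, so case 2 of Proposition 9 holds for large $m$.

Represent the classes of negative square by connected surfaces of positive genus in $X\setminus R$. All algebraic intersections vanish, so we can make the whole collection disjoint by adding tubes to the negative surfaces only. Case 1 of Proposition 9 applies to them.

Join the components of $R_1$ and the tubular neighbourhoods for $x_1,y_2,y_3,\dots$ along arcs, to form their boundary connected sum $N_1$. Form a disjoint $N_2$ in the same way from $R_2$ and $y_1,x_2,x_3,\dots$. Both are peaked. Both have $b^+>0$, because $b^+(X)\ge2$.

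The lattices $\Lambda_i=H_2(N_i)$ are each other's orthogonal complements in $\Lambda$, and they meet in zero. Consequently:

$(*)$ *A class in $H_2(X)$ whose dual vanishes on $N_2$ lies in $\Lambda_1$, and likewise with the indices exchanged.*

**Step 3: the remaining handles.** The complement $W$ of $N_1\cup N_2$ is a connected cobordism between $Y_1=\partial N_1$ and $Y_2=-\partial N_2$. Choose a handle decomposition of $W$ without 0- or 4-handles. Absorb its 1-handles into $N_1$ and its 3-handles into $N_2$. This adds boundary summands $S^1\times B^3$, so the properties in Step 2 persist.

Now $W$ has only 2-handles, and $H_1(N_1)\to H_1(X)$ is onto. Every class of $H_2(W)$ is orthogonal to $\Lambda_1\oplus\Lambda_2$, and so is torsion in $X$. Hence the intersection form and $c_1(\mathfrak s)$ vanish on $H_2(W)$.

We claim that the kernel of $H_1(Y_1)\to H_1(W)$ is torsion-free. Let $\gamma$ be a torsion element of it. Since $\operatorname{Tors}H_1(N_1)$ injects into $H_1(X)$, the class $\gamma$ also dies in $N_1$. Thus $\gamma=\partial c$ in the Mayer–Vietoris sequence, for some $c\in H_2(N_1\cup W)$.

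By $(*)$ we can subtract a class of $H_2(N_1)$ and assume that $c$ vanishes in $H_2(X)$. Then $c$ comes from $H_3(X,N_1\cup W)=H_3(N_2,\partial N_2)$, so it is carried by $Y_2\subset W$. Therefore $\gamma=\partial c=0$. The same claim holds for $Y_2$.

The groups $H_2(W,Y_1)$ and $H_2(W,Y_2)$ are dual lattices, with the cores and cocores as dual bases. Let $C_i\subset H_2(W,Y_i)$ be the kernel of the boundary map to $H_1(Y_i)$. It is the image of $H_2(W)$, and by the claim it is a direct summand.

Since the form of $W$ vanishes, $C_2$ annihilates $C_1$. Conversely, over $\mathbb Q$ the annihilator of $C_1$ is the image of $H^1(Y_1)\to H^2(W,Y_1)$. Poincaré duality identifies this map with $H_2(Y_1)\to H_2(W,Y_2)$, which factors through $H_2(W)$. So $C_2$ is exactly the annihilator of $C_1$.

Slide the handles until the first cores form a basis of $C_1$. The cocores of the remaining handles then form a basis of $C_2$. We obtain
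$$X=N_1(L_1;0)\cup N_2(L_2;0),$$
where all components of $L_i\subset\partial N_i$ are null-homologous. The linking matrices vanish because the form of $W$ does, so both links are null. As $c_1(\mathfrak s)$ vanishes on $H_2(W)$, the spin$^c$ structures are those fixed in Section 3.

**Step 4: the splitting.** By Proposition 10, choose genera such that $Q=N_2(L_2;g)$ is peaked. Embed it in $N_2(L_2;0)$ by (1), and let $P$ be its complement in $X$.

The 2-handles between $Q$ and $N_2(L_2;0)$ are attached along curves representing the $a_i$ and $b_i$. These curves have dual classes in $H^1(\partial Q)$, so the belt circles of the handles are null-homologous in $\partial N_2(L_2;0)$. Turning the handles upside down, we see that $P$ is built from $N=N_1$ by 2-handles that kill nothing in $H_1(\partial N)$. All of them lie in $W$, so their attaching link $L$ is null, and $\mathfrak s$ is again the extension fixed in Section 3.

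Finally, a class in $H^2(X)$ that vanishes on $P$ and $Q$ vanishes on $N_1$ and $N_2$. By $(*)$ its dual lies in $\Lambda_1\cap\Lambda_2=0$. ∎

*Proof of Theorems 2 and 3.* By (F3) we may assume that $X$ is split as in Proposition 13. By Proposition 10, choose genera such that $P'=N(L;g)$ is peaked, and put $Z=\partial P'$. None of these choices depends on the theory.

Let $M$ be the exterior of $L$ in $\partial N$. Since $N$ has no 3-handles, $H_1(M)\to H_1(X)$ is onto. Choose a section modulo torsion, and use it to regard $\mathbb A(X)$ as a subalgebra of $\mathbb A(M)$. For $z$ of degree $d(\mathfrak s)$, put $\zeta(z)=z\,a\in\mathbb A(Z)$, with $a$ as in Proposition 5.

Since $\delta(P)+\delta(Q)=d(\mathfrak s)+1$, the class $z\,\psi(P)$ lies in $T_{\rm red}(-\partial Q)_{1-\delta(Q)}$. In either theory,
$$|I_{X,\mathfrak s}(z)|=|\langle z\,\psi(P),\psi(Q)\rangle|=\operatorname{div}\big(z\,\psi(P)\big)=\operatorname{div}\big(\zeta(z)\,\psi(P')\big).$$
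The first equality is (F2), and the second is Lemma 7 for $Q$. The third is Proposition 5, since $J$ and its left inverse are $U$-linear and so restrict to the reduced groups.

By Lemma 7 for $P'$, the highest infinite graded piece of $T_{\rm red}(Z)$ has rank one. Any generator $\theta$ of it modulo torsion differs from $\pm\psi(P')$ by an element of finite order. Therefore
$$|I_{X,\mathfrak s}(z)|=\operatorname{div}\big(\zeta(z)\,\theta\big).\tag{5}$$

The right side of (5) depends only on the isomorphism class of the graded $\mathbb A(Z)$-module $T(Z)$. By (F5) it is the same in the two theories. This proves Theorem 3, and shows that $|\Phi_{X,\mathfrak s}(z)|=|SW_{X,\mathfrak s}(z)|$ for every $z$ of degree $d(\mathfrak s)$.

Thus $\mathbb A(X)_{d(\mathfrak s)}$ is the union of the kernels of $\Phi_{X,\mathfrak s}-SW_{X,\mathfrak s}$ and $\Phi_{X,\mathfrak s}+SW_{X,\mathfrak s}$. A group is never the union of two proper subgroups, so one sign serves for all $z$. ∎

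**Remark 14.** Theorem 2 concerns the integral invariant as constructed in [OS5]; for the underlying naturality up to sign see also [Ga]. Theorem 3 does not involve $\Phi$, and its proof needs Heegaard Floer cobordism maps only modulo 2.

**Corollary 15.** *The two theories have the same basic classes on every closed 4-manifold with $b^+>1$. In particular, all the integral Ozsváth–Szabó invariants of such a manifold vanish if it has a metric of positive scalar curvature.*

*Proof.* The first statement follows from Theorem 2. The second is then Witten's vanishing theorem for $SW$; see [KM]. ∎
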